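\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{remark}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Sc}{\mathcal R}

\begin{document}

\title[Schwarz lemma and scalar curvature]
{The Schwarz Lemma and Stochastic Completeness under a Scalar Curvature Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55; Secondary 32H02, 58J35}
\keywords{Schwarz lemma, scalar curvature, complete K\"ahler manifold, stochastic completeness}

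\begin{abstract}
In this paper, we study the Schwarz lemma for volume forms on complete K\"ahler manifolds. We show that Yau's theorem holds, with the sharp constant, under a lower bound for the scalar curvature alone. Nothing is assumed about the Ricci curvature or the volume growth. The result follows from an integral inequality which needs no pointwise curvature bound. In particular, a manifold with a nondegenerate meromorphic map to a manifold of general type of the same dimension has no complete K\"ahler metric of nonnegative scalar curvature. We also show that the Schwarz lemma in this form fails for complete Hermitian metrics. Finally, we prove that a complete K\"ahler metric whose scalar curvature is bounded below, or tends to $-\infty$ at most quadratically, is stochastically complete if the manifold is Stein or the K\"ahler class is integral.
\end{abstract}

\maketitle

\section{Introduction}

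The Schwarz lemma is a basic tool for comparing metrics and volume forms on complex manifolds. In 1938, Ahlfors \cite{Ahlfors} recognized it as a statement about curvature. Later, Chern \cite{Chern} and Kobayashi \cite{Kobayashi} found versions for volume forms in higher dimensions. In 1978, Yau \cite[Theorem~3]{Yau78} extended these to complete manifolds. Let $f:M\to N$ be a holomorphic map from a complete K\"ahler manifold to a Hermitian manifold of the same dimension $n$ whose Ricci curvature is at most $-1$. Yau proved that if the scalar curvature of $M$ is at least $-nK$, with $K\ge0$, \emph{and the Ricci curvature of $M$ is bounded below}, then $f$ multiplies volumes by at most $K^n$. The Ricci bound does not appear in the conclusion. Its role is to make the Omori-Yau maximum principle available. Mok and Yau \cite{MY} used this lemma to study K\"ahler-Einstein metrics on bounded domains. Tosatti \cite{Tosatti} extended it to almost Hermitian manifolds, and Ni \cite{Ni} to targets of larger dimension. Both extensions keep a lower bound of Ricci type on the source.

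There has also been much work on weakening the condition at infinity. Li and Yau \cite{LY} studied holomorphic maps under integral curvature conditions. Takegoshi \cite{Takegoshi} and Pigola, Rigoli and Setti \cite{PRS} based the maximum principle on volume growth conditions such as $\log\Vol(B_r)=O(r^2)$. If the pulled-back volume form has finite mass, one can instead apply Yau's $L^p$ Liouville theorem \cite{Yau76}. For integral inequalities on compact sources, see Zhang \cite{Zhang}. The maximum principles in these works are Riemannian in nature, and in that generality scalar curvature gives no control at infinity, see Example~\ref{ex riemannian}. To our knowledge, it has remained open for $n\ge2$ whether completeness and the scalar curvature bound are enough. The lemma is sometimes quoted in this form, but we know of no earlier proof.

For the K\"ahler-Ricci flow, estimates with no condition at infinity other than completeness were obtained recently by Huang and Peng \cite{HP}, in their work on strong uniqueness for the Chern-Ricci flow. Their central estimate \cite[Lemma~3.2]{HP} has three steps. First, a potential built from the logarithm of a volume ratio is modified by a function which comes from a positivity assumption. Second, a scalar curvature lower bound and the arithmetic-geometric mean inequality give a superlinear differential inequality on the set where the modified potential has the wrong sign. Third, the superlinear term absorbs the errors of the cutoff argument of Chen \cite{Chen}.

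In this paper, we remove the Ricci hypothesis from Yau's theorem. When the metric is the initial value of a complete K\"ahler-Ricci flow defined for all time, the argument of \cite{HP} applies almost directly, as we explain in the appendix. A general complete K\"ahler metric has no such flow, and we give an $L^2$ argument for a fixed metric, which has three similar steps.

Our conventions are as follows. All manifolds are connected and have no boundary, and $n$ denotes the complex dimension. For a Hermitian metric $h$ with form $\omega=\sqrt{-1}\,h_{i\bar j}\,dz^i\wedge d\bar z^j$, we write
\[
 \Ric(\omega):=-\ddb\log\det(h_{i\bar j}),\qquad
 \Sc:=\tr_\omega\Ric(\omega),\qquad
 \Delta:=h^{i\bar j}\partial_i\partial_{\bar j}.
\]
If $\omega$ is K\"ahler, then $\Sc$ and $\Delta$ are the scalar curvature and the Laplace-Beltrami operator of the Riemannian metric $g:=2h$, and $\omega^n$ is a constant multiple of its volume form. Distances and gradients refer to $g$. We fix a point $o\in M$ and let $r:=d(o,\cdot)$ and $B_R:=\{r<R\}$. We also write $a_\pm:=\max\{\pm a,0\}$.

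A \emph{negatively curved pseudo-volume form} on $M$ is a continuous nonnegative $(n,n)$-form $\mu\not\equiv0$ which is smooth on $\{\mu>0\}$ and satisfies there
\begin{equation}\label{eqn negative}
 \theta:=\ddb\log\mu\ge0,\qquad \theta^n\ge\mu.
\end{equation}
Here $\log\mu$ is the logarithm of the density of $\mu$ in holomorphic coordinates. The main example is $\mu=f^*\omega_N^n$, where $\Ric(\omega_N)\le-\omega_N$ and $f$ is nondegenerate, that is, of rank $n$ at some point.

\begin{theorem}\label{thm main}
Let $(M^n,\omega)$ be a complete K\"ahler manifold with
\[
 \Sc\ge-nK
\]
for some $K\ge0$, and let $\mu$ be a negatively curved pseudo-volume form on $M$. Then $K>0$ and
\[
 \mu\le K^n\omega^n\quad\text{on}\quad M.
\]
If equality holds at one point, then it holds everywhere and $\Ric(\omega)=-K\omega$.
\end{theorem}

The manifold need not be pseudoconvex, the K\"ahler class is arbitrary, and $\mu$ may have infinite mass. We deduce Theorem~\ref{thm main} from the following integral inequality.

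\begin{theorem}\label{thm integral}
Let $(M^n,\omega)$ be a complete K\"ahler manifold, let $\mu$ be a negatively curved pseudo-volume form on $M$, and let $\rho:=(\mu/\omega^n)^{1/n}$. Suppose that $(\Sc+nK)_-$ is integrable for some $K\ge0$. Then $n\rho+\Sc$ is integrable on $\{\rho>K\}$, and
\[
 \int_{\{\rho>K\}}(n\rho+\Sc)\,\omega^n\le0.
\]
\end{theorem}

Let us outline the argument. By \eqref{eqn negative}, the canonical bundle is positive on $\{\mu>0\}$. Since $M$ is complete and K\"ahler, the $L^2$ theory of $\bar\partial$ gives a square-integrable pluricanonical form $\sigma$, with no curvature assumption on $\omega$. We modify the potential $\log(\mu/\omega^n)$ by a small multiple of $\log|\sigma|^2$, as in Tsuji's barrier method \cite{Tsuji}. This costs only a small fraction of $\theta$, so the scalar curvature bound and the trace inequality still give a superlinear inequality where the modified potential is too large, apart from a set of small volume. In return, $\sigma$ provides a finite measure which controls the volume of that region in terms of the superlinear term. A Lipschitz cutoff then takes the place of the parabolic cutoff in \cite{Chen,HP}.

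For holomorphic maps, Theorem~\ref{thm main} reads as follows.

\begin{corollary}\label{cor maps}
Let $(M^n,\omega)$ be a complete K\"ahler manifold with $\Sc\ge-nK$ for some $K\ge0$. Let $(N^n,\omega_N)$ be a Hermitian manifold with $\Ric(\omega_N)\le-\omega_N$, and let $f:M\to N$ be a nondegenerate holomorphic map. Then $K>0$ and
\[
 f^*\omega_N^n\le K^n\omega^n.
\]
If equality holds at one point, then $f^*\omega_N=K\omega$ and $f$ is a covering map.
\end{corollary}

In particular, a complete K\"ahler metric with $\Ric(\omega)=-\omega$ has pointwise the smallest volume form among all complete K\"ahler metrics with $\Sc\ge-n$ on the same complex manifold. The K\"ahler condition on the source is essential. For $n\ge2$, the unit ball carries a complete Hermitian metric with $\Ric(\omega)=0$, see Example~\ref{ex hermitian}.

Theorem~\ref{thm integral} also gives an $L^p$ form of the Schwarz lemma, and an obstruction to nonnegative scalar curvature.

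\begin{corollary}\label{cor Lp}
For every complete K\"ahler manifold $(M^n,\omega)$ and every negatively curved pseudo-volume form $\mu$ on $M$,
\[
 n\,\bigl\|(\mu/\omega^n)^{1/n}\bigr\|_{L^p(\omega^n)}
 \le\|\Sc_-\|_{L^p(\omega^n)}
 \quad\text{for all}\quad 1\le p\le\infty.
\]
In particular, $n^n\int_M\mu\le\int_M\Sc_-^n\,\omega^n$.
\end{corollary}

\begin{corollary}\label{cor general type}
Let $(M^n,\omega)$ be a complete K\"ahler manifold with a nondegenerate meromorphic map to a projective manifold $X^n$ of general type. If $\Sc_-$ is integrable, then $\Sc$ is integrable and $\int_M\Sc\,\omega^n<0$. In particular, no open subset of a covering space of $X$ carries a complete K\"ahler metric with $\Sc\ge0$.
\end{corollary}

Finally, we ask whether the maximum principle itself survives under a scalar curvature bound. A Riemannian manifold is \emph{stochastically complete} if its minimal heat kernel has total mass one. This is equivalent to uniqueness for bounded solutions of the heat equation \cite[Theorem~6.2]{Grigoryan}, and to the weak form of the Omori-Yau principle \cite{PRS}. For complete manifolds, Yau \cite{YauHeat} proved it under a Ricci lower bound. It remains true if the Ricci curvature is at least $-A(1+r^2)$, see \cite{Hsu,Grigoryan}. For a large class of K\"ahler manifolds, we can replace the Ricci curvature by the scalar curvature.

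\begin{theorem}\label{thm stochastic}
Let $(M^n,\omega)$ be a complete K\"ahler manifold with
\[
 \Sc\ge-A_0(1+r^2)
\]
for some $A_0\ge0$. Suppose that one of the following holds:
\begin{enumerate}
 \item[(i)] $M$ is Stein;
 \item[(ii)] the periods of $\omega$ on $\pi_2(M)$ form a discrete subgroup of $\mathbb R$.
\end{enumerate}
Then $(M,\omega)$ is stochastically complete.
\end{theorem}

Condition (ii) holds if $\pi_2(M)=0$, if $\omega$ is exact, or if a positive multiple of $[\omega]$ is integral. The exponent $2$ is optimal in every dimension, see Example~\ref{ex riemannian}. We do not know whether Theorem~\ref{thm stochastic} holds when both (i) and (ii) fail.

The paper has the following plan. Section~\ref{sec maximum} contains the maximum principles, which are purely Riemannian. In Section~\ref{sec potentials}, we construct the modified potential and prove Theorems~\ref{thm main} and~\ref{thm integral}. The corollaries and the examples are in Section~\ref{sec consequences}, and Theorem~\ref{thm stochastic} is proved in Section~\ref{sec stochastic}. Appendix~\ref{sec appendix} gives the parabolic proof of a special case of Theorem~\ref{thm main}.

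\medskip

{\bf AI disclosure statement.} This manuscript, including its proofs, was produced by an AI system.

\section{Some integral maximum principles}\label{sec maximum}

In this section, we prove two maximum principles on a complete Riemannian manifold $(M,g)$. In both, an integrable auxiliary function replaces the usual assumptions on curvature or volume growth. The use of high powers of a cutoff is standard, see \cite{MP}. The use of high powers of a subsolution follows the volume growth arguments in \cite{Takegoshi,PRS}. Integrals are taken with respect to the Riemannian measure.

We call a function $H$ with values in $[-\infty,+\infty)$ \emph{admissible} if $e^H$ is continuous and $H$ is smooth on $\{H>-\infty\}$. Differential inequalities for $H$ are required only on this open set. The set $\{H\ge0\}$ is closed and is contained in it.

\begin{lemma}\label{lem parts}
Let $H$ be admissible on a Riemannian manifold, and let $\zeta$ be a Lipschitz function with compact support. Let $\beta\in C^1([0,+\infty))$ satisfy $\beta(0)=0$ and $\beta'>0$ on $(0,+\infty)$. Then
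\begin{equation}\label{eqn parts}
 \int_{\{H>0\}}\Bigl(\zeta^2\beta(H)\Delta H+\zeta^2\beta'(H)|\nabla H|^2
 +2\zeta\beta(H)\langle\nabla\zeta,\nabla H\rangle\Bigr)=0,
\end{equation}
and
\begin{equation}\label{eqn test}
 \int_{\{H>0\}}\zeta^2\beta(H)\Delta H
 \le\int_{\{H>0\}}\frac{\beta(H)^2}{\beta'(H)}|\nabla\zeta|^2.
\end{equation}
\end{lemma}

\begin{proof}
The vector field $\zeta^2\beta(H_+)\nabla H$ is Lipschitz and has compact support in $\{H>-\infty\}$. The divergence theorem gives \eqref{eqn parts}. Completing the square gives \eqref{eqn test}.
\end{proof}

\begin{proposition}\label{prop superlinear}
Let $(M,g)$ be complete, let $H$ be admissible, and let $\Omega:=\{H>0\}$. Let $P,E,Y$ be nonnegative measurable functions on $\Omega$, with $E$ and $Y$ integrable. Suppose that, for some integer $k\ge2$,
\begin{equation}\label{eqn superlinear}
 \Delta H\ge P-E\quad\text{and}\quad
 (1+H)^{2k}\le Y(Y+P)^{k-1}\quad\text{on}\quad\Omega.
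\end{equation}
Then $\int_\Omega P\le\int_\Omega E$.
\end{proposition}

\begin{proof}
Fix $a\in(0,1)$ and let $\beta(s):=s/(a+s)$. Then $0\le\beta\le1$ and
\[
 \frac{\beta(s)^2}{\beta'(s)}=\frac{s^2}{a}\le\frac1a\,\beta(s)(1+s)^2.
\]
Let $\xi:=\min\{1,(2-r/R)_+\}$. This function has compact support by completeness, and $|\nabla\xi|\le1/R$. The integral
\[
 I:=\int_\Omega\xi^{2k}\beta(H)P
\]
is finite, since $P\le\Delta H+E$ and $\Delta H$ is bounded on compact subsets of $\{H\ge0\}$. By \eqref{eqn test} with $\zeta=\xi^k$,
\[
 I\le\int_\Omega E+\frac{k^2}{aR^2}\int_\Omega\xi^{2k-2}\beta(H)(1+H)^2.
\]
By \eqref{eqn superlinear} and Young's inequality,
\[
 \xi^{2k-2}(1+H)^2\le Y^{1/k}\bigl(\xi^{2k}(Y+P)\bigr)^{1-1/k}
 \le2Y+\xi^{2k}P.
\]
Therefore
\[
 \Bigl(1-\frac{k^2}{aR^2}\Bigr)I\le\int_\Omega E+\frac{2k^2}{aR^2}\int_\Omega Y.
\]
Let $R\to+\infty$ and then $a\to0^+$. The result follows by monotone convergence.
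\end{proof}

The second principle is a criterion for stochastic completeness. We use the following fact \cite[Theorem~6.2]{Grigoryan}: if $M$ is stochastically incomplete, then for every $\lambda>0$ the equation $\Delta u=\lambda u$ has a bounded positive solution.

\begin{proposition}\label{prop criterion}
Let $(M,g)$ be complete and let $A\ge1$. Suppose that every nonempty open subset of $M$ contains a compact set $F$ of positive volume with the following property. There is $C>0$ such that, for all sufficiently large $R$, some admissible function $s$ on $B_{4R}$ satisfies
\begin{equation}\label{eqn criterion}
 \Delta s\ge-AR^2,\qquad\int_{B_{4R}}e^s\le C,\qquad\int_F|s|\le C.
\end{equation}
Then $M$ is stochastically complete.
\end{proposition}

\begin{proof}
Suppose not. Let $\lambda:=\max\{4A,25\}$, and let $u>0$ satisfy $\Delta u=\lambda u$ and $\sup_Mu=1$. Choose $F\subset\{u>7/8\}$ as in the hypothesis, and define $\delta>0$ by $45A\delta=\Vol(F)/16$. After subtracting from $s$ a constant independent of $R$ and enlarging $C$, we may assume that $\int_{B_{4R}}e^s\le\delta$. Below, $R\ge1$ is large and $F\subset B_{R/2}$.

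We first truncate $s$ from above. Apply \eqref{eqn parts} to $s+2$, with $\beta$ the identity and $\zeta=\min\{1,(3-r/R)_+\}$. Both $(s+2)_+$ and $(s+2)_+^2$ are at most $e^{s+2}$. By Young's inequality,
\begin{equation}\label{eqn energy}
 \int_{B_{2R}\cap\{s>-2\}}|\nabla s|^2
 \le(2AR^2+4R^{-2})e^2\delta\le\frac{R^2}{16}\Vol(F).
\end{equation}
Let $\gamma:\mathbb R\to\mathbb R$ be smooth, with $\gamma(x)=x$ for $x\le-2$, $\gamma'(x)=0$ for $x\ge0$, and $-1\le\gamma''\le0$. Then
\[
 0\le\gamma'\le1,\qquad -|x|-2\le\gamma(x)\le\min\{x,0\}.
\]
The function $Q:=-\gamma''(s)|\nabla s|^2$, extended by zero to $\{s=-\infty\}$, is smooth and nonnegative, and
\[
 \Delta\gamma(s)\ge-AR^2-Q.
\]
Choose an open set $D$ with smooth boundary such that $\overline{B_R}\subset D\subset B_{2R}$. Solve
\[
 \lambda v-\Delta v=Q\quad\text{in}\quad D,\qquad v=0\quad\text{on}\quad\partial D.
\]
Then $v\ge0$, and hence $\int_D\Delta v\le0$. By \eqref{eqn energy},
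\begin{equation}\label{eqn v}
 \int_Dv\le\int_DQ\le\frac{R^2}{16}\Vol(F).
\end{equation}

Now consider the admissible function
\[
 H:=u-\frac14+\frac{\gamma(s)-v}{R^2}\quad\text{on}\quad D.
\]
We have $H\le1$. Since $\gamma\le0$ and $A\le\lambda/4$,
\begin{equation}\label{eqn H linear}
 \Delta H\ge\lambda u-A-\lambda R^{-2}v\ge\lambda H.
\end{equation}
Where $H>0$, we have $s\ge\gamma(s)>-R^2$. Thus
\begin{equation}\label{eqn H volume}
 \Vol(\{H>0\})\le\delta e^{R^2}.
\end{equation}
By \eqref{eqn criterion} and \eqref{eqn v}, we have $\int_F(v-\gamma(s))\le R^2\Vol(F)/8$ for large $R$. Hence $v-\gamma(s)\le R^2/4$ on a subset $F_R\subset F$ with $\Vol(F_R)\ge\Vol(F)/2$. On $F_R$, we have $H\ge3/8>e^{-1}$.

Finally, let $p:=R^2$ and
\[
 \zeta:=\exp\Bigl(\tfrac12\sqrt\lambda\,R\,(R-r)_+\Bigr)-1.
\]
This function vanishes outside $B_R$, and $|\nabla\zeta|^2\le\frac12\lambda p(\zeta^2+1)$. By \eqref{eqn H linear} and \eqref{eqn test} with $\beta(x)=x^p$,
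\[
 \lambda\int_{B_R}\zeta^2H_+^{p+1}\le\frac\lambda2\int_{B_R}(\zeta^2+1)H_+^{p+1}.
\]
Together with \eqref{eqn H volume}, this gives
\[
 \frac{\Vol(F)}2\bigl(e^{\sqrt\lambda R^2/4}-1\bigr)^2e^{-R^2-1}
 \le\int_{B_R}\zeta^2H_+^{p+1}\le\int_{B_R}H_+^{p+1}\le\delta e^{R^2}.
\]
Since $\sqrt\lambda\ge5$, this is impossible for large $R$.
\end{proof}

\section{Potential estimates and the Schwarz lemma}\label{sec potentials}

In this section, we first produce the holomorphic section which modifies the potential. We then verify \eqref{eqn superlinear} and prove Theorems~\ref{thm main} and~\ref{thm integral}.

We write a singular Hermitian metric on a holomorphic line bundle $L$ as $e^{-\Phi}$, where $\Phi$ stands for its local weights. Its curvature is $\ddb\Phi$. We write $|\cdot|_\Phi$ for the pointwise norm on $L$-valued forms induced by $\omega$ and $e^{-\Phi}$. We need two standard results.

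\begin{enumerate}
\item[(a)] (Ohsawa-Takegoshi \cite{OT}.) Let $\Phi$ be plurisubharmonic on the unit ball of $\mathbb C^n$, with $\Phi(0)>-\infty$. Then there is a holomorphic function $f$ on the ball with $f(0)=1$ and $\int|f|^2e^{-\Phi}\le C_ne^{-\Phi(0)}$, where $C_n$ depends only on $n$.

\item[(b)] (Demailly \cite[Th\'eor\`eme~5.1]{Demailly}.) Let $(X^n,\omega)$ be a K\"ahler manifold which admits some complete K\"ahler metric. Suppose that $\ddb\Phi\ge b\,\omega$ as currents, where $b\ge0$ is continuous. Let $\alpha$ be a $\bar\partial$-closed $L$-valued $(n,1)$-form with $\int_Xb^{-1}|\alpha|_\Phi^2\,\omega^n<+\infty$. Then $\alpha=\bar\partial v$ for some $v$ with
\[
 \int_X|v|_\Phi^2\,\omega^n\le\int_Xb^{-1}|\alpha|_\Phi^2\,\omega^n.
\]
\end{enumerate}

The next lemma is a well-known consequence. We include the proof because the uniformity of the constant matters in Section~\ref{sec stochastic}.

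\begin{lemma}\label{lem section}
Let $(M,\omega)$ be a K\"ahler manifold, and let $U=\{|z|<1\}$ be a relatively compact ball in a coordinate chart centered at $x\in M$. There is a constant $C_U>0$ with the following property. Let $X\supset\overline U$ be a domain in $M$ which admits a complete K\"ahler metric. Let $L$ be a holomorphic line bundle on $X$ with a singular metric $e^{-\Phi}$ whose weights are plurisubharmonic, such that
\[
 \Phi(x)>-\infty\quad\text{and}\quad\ddb\Phi\ge C_U\,\omega\quad\text{on}\quad U.
\]
Then $K_X\otimes L$ has a holomorphic section $\tau$ with
\[
 |\tau|_\Phi(x)=1\quad\text{and}\quad\int_X|\tau|_\Phi^2\,\omega^n\le C_U.
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on the chart and on $\omega|_{\overline U}$. The bundle $L$ is trivial on $U$. By (a), there is a holomorphic section $\tau_0$ of $K_X\otimes L$ over $U$ with $|\tau_0|_\Phi(x)=1$ and $\int_U|\tau_0|_\Phi^2\,\omega^n\le C$.

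Fix a cutoff $0\le\chi\le1$ which has compact support in $U$ and equals $1$ on $\{|z|\le1/2\}$. Let
\[
 \Phi':=\Phi+n\chi\log|z|^2\le\Phi.
\]
If $C_U$ is large, then $\ddb\Phi'\ge\omega$ on $U$, and $\ddb\Phi'\ge0$ on $X$. The form $\alpha:=\bar\partial\chi\wedge\tau_0$ has compact support in $U\cap\{|z|\ge1/2\}$. By (b), there is $v$ with $\bar\partial v=\alpha$ and
\[
 \int_X|v|_\Phi^2\,\omega^n\le\int_X|v|_{\Phi'}^2\,\omega^n\le C.
\]
Near $x$, the section $v$ is holomorphic, $\Phi$ is bounded above, and $|z|^{-2n}$ is not integrable. Hence $v(x)=0$, and we may take $\tau:=\chi\tau_0-v$.
\end{proof}

\begin{lemma}\label{lem q}
Let $(M,\omega)$ be a complete K\"ahler manifold with a negatively curved pseudo-volume form $\mu$. Then there are an integer $m\ge2$ and a smooth function $q\ge0$ on $\{\mu>0\}$, positive almost everywhere on $M$, such that
\begin{equation}\label{eqn q}
 \int_{\{\mu>0\}}q\,\mu<+\infty\quad\text{and}\quad
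 \ddb\log q=-m\theta\quad\text{on}\quad\{q>0\}.
\end{equation}
Moreover, for $0<\varepsilon<1/m$, the form $q^\varepsilon\mu$ extends continuously by zero to $M$.
\end{lemma}

\begin{proof}
In coordinates, write $\mu=e^\phi\prod_j\sqrt{-1}\,dz^j\wedge d\bar z^j$. The function $\phi$ is upper semicontinuous, and it is plurisubharmonic on the open set where it is finite. It is therefore plurisubharmonic on the whole chart. Since $M$ is connected and $\mu\not\equiv0$, the set $\{\mu=0\}$ has measure zero. The functions $\phi$ are the weights of a singular metric on $K_M$.

By \eqref{eqn negative}, $\theta$ is positive definite on $\{\mu>0\}$. Choose a coordinate ball $U$ with $\overline U\subset\{\mu>0\}$, and choose $m$ with $(m-1)\theta\ge C_U\omega$ on $U$. Apply Lemma~\ref{lem section} with $X=M$, $L=K_M^{m-1}$ and $\Phi=(m-1)\phi$. We obtain a nonzero holomorphic section $\sigma=a\,(dz^1\wedge\dots\wedge dz^n)^{\otimes m}$ of $K_M^m$. Let
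\[
 q:=|a|^2e^{-m\phi}.
\]
This function does not depend on the coordinates, and $q\mu$ is a constant multiple of $|\sigma|_\Phi^2\,\omega^n$. This proves \eqref{eqn q}. The density of $q^\varepsilon\mu$ is $|a|^{2\varepsilon}e^{(1-m\varepsilon)\phi}$, which is continuous and vanishes on $\{\mu=0\}$.
\end{proof}

We now estimate the modified potential. The trace inequality in the next proof goes back to Chern \cite{Chern}. For its parabolic counterpart, see \cite[Lemmas~3.1 and~3.2]{HP}.

\begin{lemma}\label{lem potential}
Under the assumptions of Theorem~\ref{thm integral}, let $G:=\Sc+nK$, and let $m$ and $q$ be as in Lemma~\ref{lem q}. Then, for every $\kappa>K$,
\begin{multline}\label{eqn potential}
 \int_{\{\rho>\kappa,\ 0<q\le1\}}\bigl(n(\rho-K)+G_+\bigr)\,\omega^n\\
 \le\int_{\{\rho>K\}}G_-\,\omega^n+\int_{\{q>1\}}G_-\,\omega^n
 +\frac{nK}{\kappa^n}\int_{\{\mu>0\}}q\,\mu.
\end{multline}
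\end{lemma}

\begin{proof}
Take $\varepsilon\in(0,1/m)$ so small that $c:=(1-m\varepsilon)\kappa-K$ is positive. Let
\[
 w:=\log\frac{\mu}{\kappa^n\omega^n},\qquad
 H:=w+\varepsilon\log q,\qquad Y_0:=qe^w,
\]
where $H:=-\infty$ on $\{\mu=0\}$. Thus $\rho=\kappa e^{w/n}$. By Lemma~\ref{lem q}, $H$ is admissible and
\[
 \int Y_0\,\omega^n=\kappa^{-n}\int q\,\mu<+\infty.
\]
Where $H$ is finite, we have $\ddb H=(1-m\varepsilon)\theta+\Ric(\omega)$. The arithmetic-geometric mean inequality and \eqref{eqn negative} give $\tr_\omega\theta\ge n\rho$. Hence
\begin{equation}\label{eqn trace}
 \Delta H\ge n(1-m\varepsilon)\rho-nK+G_+-G_-.
\end{equation}

Split $\Omega:=\{H>0\}$ into $\Omega_1:=\Omega\cap\{q\le1\}$ and $\Omega_2:=\Omega\cap\{q>1\}$. Define
\[
 P:=\bigl(n(1-m\varepsilon)\rho-nK+G_+\bigr)\mathbf 1_{\Omega_1},\qquad
 E:=G_-+nK\,\mathbf 1_{\Omega_2}.
\]
By \eqref{eqn trace}, we have $\Delta H\ge P-E$ on $\Omega$. Fix an integer $k\ge1+n/\varepsilon$.

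On $\Omega_1$, we have $0<H\le w$ and $q>e^{-w/\varepsilon}$. It follows that $P\ge c\,e^{w/n}>0$, and
\[
 Y_0P^{k-1}\ge c^{k-1}\exp\Bigl(w-\frac w\varepsilon+\frac{(k-1)w}n\Bigr)
 \ge c^{k-1}e^w\ge c'(1+H)^{2k},
\]
where $c'>0$ depends only on $c$ and $k$.

On $\Omega_2$, we have $Y_0\ge q^\varepsilon e^w=e^H>1$. Therefore
\[
 (1+H)^2\le2Y_0\quad\text{on}\quad\Omega_2,\qquad
 \int_{\Omega_2}\omega^n\le\kappa^{-n}\int q\,\mu.
\]
In particular, $E$ is integrable.

These estimates show that \eqref{eqn superlinear} holds with $Y:=\max\{2,1/c'\}\,Y_0$. By Proposition~\ref{prop superlinear},
\[
 \int_{\Omega_1}P\,\omega^n\le\int_\Omega E\,\omega^n.
\]
Since $\Omega_1\subset\{\rho>K\}$, the last integral is at most the right-hand side of \eqref{eqn potential}, which does not depend on $\varepsilon$. Every point with $\rho>\kappa$ and $0<q\le1$ lies in $\Omega_1$ for all small $\varepsilon$. Letting $\varepsilon\to0^+$ and using Fatou's lemma, we obtain \eqref{eqn potential}.
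\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm integral}]
For every $\delta>0$, the function $\delta q$ also has the properties in Lemma~\ref{lem q}. Apply \eqref{eqn potential} to $\delta q$ and let $\delta\to0^+$. The second term on the right tends to zero by dominated convergence, and the third is a multiple of $\delta$. The domains on the left increase to $\{\rho>\kappa\}$, up to a null set. Letting $\kappa\to K^+$ afterwards, we obtain
\begin{equation}\label{eqn final}
 \int_{\{\rho>K\}}\bigl(n(\rho-K)+G_+\bigr)\,\omega^n
 \le\int_{\{\rho>K\}}G_-\,\omega^n<+\infty.
\end{equation}
Since $n\rho+\Sc=n(\rho-K)+G_+-G_-$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Here $G_-=0$. By \eqref{eqn final}, the open set $\{\rho>K\}$ is empty. Thus $\mu\le K^n\omega^n$, and $K>0$ because $\mu\not\equiv0$.

On $\{\mu>0\}$, the function $w:=n\log(\rho/K)\le0$ satisfies
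\[
 \Delta w=\tr_\omega\theta+\Sc\ge nK(e^{w/n}-1)\ge Kw.
\]
By the strong maximum principle, the closed set $\{\rho=K\}$ is open. If it is nonempty, then $w\equiv0$. In that case $\tr_\omega\theta=-\Sc\le nK$ and $\theta^n\ge K^n\omega^n$, which forces $\theta=K\omega$. Finally, $\theta+\Ric(\omega)=\ddb w=0$.
\end{proof}

\section{Consequences and examples}\label{sec consequences}

In this section, we prove the corollaries stated in the introduction. We then give examples which show the role of the hypotheses.

\begin{proof}[Proof of Corollary~\ref{cor maps}]
Let $\mu:=f^*\omega_N^n$. On $\{\mu>0\}$, the map $f$ is a local biholomorphism, and $\theta=-f^*\Ric(\omega_N)\ge f^*\omega_N$. Hence \eqref{eqn negative} holds and Theorem~\ref{thm main} applies. In the case of equality, $f^*\omega_N\le\theta=K\omega$, and the two sides have the same determinant. Thus $f^*\omega_N=K\omega$. A local isometry from a complete manifold to a connected manifold is a covering map.
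\end{proof}

\begin{remark}
The target may have larger dimension. Suppose that $N$ is K\"ahler and that its $n$-Ricci curvature in the sense of \cite{Ni} is at most $-1$. This means that $\sum_{j=1}^nR^N(e_1,\bar e_1,e_j,\bar e_j)\le-1$ for all orthonormal $(1,0)$-vectors $e_1,\dots,e_n$. Let $f:M^n\to N$ be holomorphic and of rank $n$ at some point. By the Gauss equation, $\Ric(f^*\omega_N)\le-f^*\omega_N$ wherever $f$ is an immersion. Thus Theorem~\ref{thm main} applies to $\mu=(f^*\omega_N)^n$, and the corresponding volume estimate of \cite{Ni} holds without a Ricci lower bound on $M$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor Lp}]
The case $p=\infty$ is Theorem~\ref{thm main}. For every $K\ge0$, we have
\[
 \int_M(\rho-K)_+\,\omega^n\le\int_M\Bigl(\frac{\Sc_-}n-K\Bigr)_+\omega^n.
\]
This is trivial if the right-hand side is infinite, and otherwise it follows from \eqref{eqn final}. Taking $K=0$ gives the case $p=1$. For $1<p<\infty$, we integrate in $K$, using
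\[
 x^p=p(p-1)\int_0^\infty(x-K)_+K^{p-2}\,dK\quad\text{for}\quad x\ge0.
\]
The last assertion is the case $p=n$.
\end{proof}

Equality holds in Corollary~\ref{cor Lp} if $M$ is compact, $\Ric(\omega)=-\omega$ and $\mu=\omega^n$.

\begin{proof}[Proof of Corollary~\ref{cor general type}]
We use the pseudo-volume form of Kobayashi and Ochiai \cite{KO}. By Kodaira's lemma, $K_X^\ell\cong L\otimes\mathcal O(Z)$ for some $\ell\ge1$, where $L$ is very ample and $Z$ is an effective divisor. Let $s_0,\dots,s_d$ be the sections of $K_X^\ell$ obtained by multiplying a basis of $H^0(X,L)$ by a defining section of $Z$. Then
\[
 \mu_X:=c\Bigl(\sum_j|s_j|^2\Bigr)^{1/\ell}
\]
is a continuous nonnegative $(n,n)$-form. Outside $Z$, the form $\ddb\log\mu_X$ is the restriction of a K\"ahler form on $X$ which does not depend on $c$. Since $X$ is compact, $\mu_X$ satisfies \eqref{eqn negative} for small $c>0$.

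Let $f$ be the given meromorphic map. Its indeterminacy set has codimension at least two, so the pluricanonical forms $f^*s_j$ extend holomorphically to $M$. The form $\mu:=c\,(\sum_j|f^*s_j|^2)^{1/\ell}$ is not identically zero. It satisfies \eqref{eqn negative} on a dense open subset of $\{\mu>0\}$, and hence on all of $\{\mu>0\}$. This set has full measure. By \eqref{eqn final} with $K=0$, the function $\Sc$ is integrable and
\[
 \int_M\Sc\,\omega^n\le-n\int_M\rho\,\omega^n<0.\qedhere
\]
\end{proof}

\begin{example}\label{ex hermitian}
Theorem~\ref{thm main} fails for complete Hermitian metrics when $n\ge2$. On the unit ball $\mathbb B^n$, let
\[
 \omega_{\mathrm E}:=\ddb|z|^2,\qquad
 \nu:=|z|^{-2}\sqrt{-1}\,\partial|z|^2\wedge\bar\partial|z|^2.
\]
For $z\ne0$, the eigenvalues of $\nu$ with respect to $\omega_{\mathrm E}$ are $1,0,\dots,0$. Let $a=a(|z|)>0$ be smooth, equal to $1$ near the origin and to $(1-|z|)^{-2}$ near the boundary. Define
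\[
 \omega:=a^{n-1}\nu+a^{-1}(\omega_{\mathrm E}-\nu).
\]
Then $\omega^n=\omega_{\mathrm E}^n$, so $\Ric(\omega)=0$. The metric is complete, because $\omega\ge a^{n-1}\nu$ and $\int_0^1a(t)^{(n-1)/2}\,dt=+\infty$. However, the volume form of the complex hyperbolic metric with Ricci curvature $-1$ satisfies \eqref{eqn negative}.
\end{example}

\begin{example}\label{ex riemannian}
A manifold with a bounded solution of $\Delta u=1$ is stochastically incomplete. Indeed, $u+t$ then solves the heat equation, is bounded on finite time intervals, and exceeds its initial supremum.

On $\mathbb R\times S^1\times S^2$, consider the complete metric
\[
 g:=dx^2+e^{6x^4}d\vartheta^2+\varepsilon^2e^{-2x^4}g_{S^2}.
\]
Its scalar curvature is $2\varepsilon^{-2}e^{2x^4}$ plus a polynomial in $x$ which does not depend on $\varepsilon$. It is therefore at least $1$ for small $\varepsilon$. The function
\[
 u(x):=\int_0^xe^{-y^4}\int_0^ye^{t^4}\,dt\,dy
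\]
is bounded and satisfies $\Delta u=u''+4x^3u'=1$. Thus uniformly positive scalar curvature does not imply stochastic completeness for complete Riemannian metrics.

Next, consider a metric $dr^2+a(r)^2d\vartheta^2$ on the plane, with $a(r)=\exp(r^{2+\varepsilon})$ for large $r$. Its curvature is at least $-C(1+r^{2+2\varepsilon})$. The function $u(r):=\int_0^ra(y)^{-1}\int_0^ya(t)\,dt\,dy$ is bounded and satisfies $\Delta u=1$. The product of this surface with $\mathbb C^{n-1}$ is complete, contractible and Stein. Hence the exponent $2$ in Theorem~\ref{thm stochastic} cannot be increased.
\end{example}

\section{Stochastic completeness of K\"ahler manifolds}\label{sec stochastic}

In this section, we prove Theorem~\ref{thm stochastic} by constructing the functions required in Proposition~\ref{prop criterion}. The positivity now comes from the K\"ahler form. We use the standard fact that a closed real $(1,1)$-form with periods in $2\pi\mathbb Z$ is the curvature of a smooth Hermitian metric on a holomorphic line bundle.

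\begin{proposition}\label{prop weights}
Let $(M,\omega)$ be a complete K\"ahler manifold. Suppose that $M$ is Stein, or that a positive multiple of $\omega$ has periods in $2\pi\mathbb Z$. For every $x\in M$, there is $C_x>0$ with the following property. On every relatively compact open set $D$ containing $x$, there is an admissible function $s$ such that
\[
 s(x)=0,\qquad\int_De^s\,\omega^n\le C_x,\qquad
 \ddb s\ge\Ric(\omega)-C_x\,\omega.
\]
\end{proposition}

\begin{proof}
Fix a coordinate ball $U$ centered at $x$, and let $C_U$ be given by Lemma~\ref{lem section}.

In the second case, there is a Hermitian line bundle $L$ on $M$ with curvature $k\omega$ for some real $k\ge C_U$. Let $\tau$ be the section given by Lemma~\ref{lem section} with $X=M$, and let $s:=\log|\tau|^2$. Outside the zero set of $\tau$, we have $\ddb s=\Ric(\omega)-k\omega$. This proves the claim.

Now suppose that $M$ is Stein. We approximate $\omega$ by a rational form. To keep the constants independent of the denominator, we use the $L^{2/m}$ iteration of Berndtsson and P\u aun \cite{BP}.

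After enlarging $D$, we may assume that $\overline U\subset D\subset\subset D'\subset\subset M$, where $D$ and $D'$ are components of regular sublevel sets of a smooth strictly plurisubharmonic exhaustion. Both are Stein, so they admit complete K\"ahler metrics. The space $H^2(D',\mathbb R)$ is finite-dimensional and is spanned by integral classes. By Cartan's Theorem~B, each integral class is the first Chern class of a holomorphic line bundle, and so it is represented by a closed real $(1,1)$-form. Adding to $\omega$ a small linear combination of such forms, we obtain a closed real $(1,1)$-form $\omega'$ on $D'$ such that $[\omega']/2\pi$ is rational and
\[
 \tfrac12\omega\le\omega'\le2\omega\quad\text{on}\quad D.
\]
Fix an integer $k\ge2C_U$, independently of $D$. For some integer $m\ge2$, there is a Hermitian line bundle $L$ on $D'$ with curvature $mk\omega'$. Let $|\cdot|$ denote the smooth pointwise norm on $K_{D'}^m\otimes L$ induced by $\omega$ and the metric of $L$.

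Let $\mathcal A$ be the set of holomorphic sections $\sigma$ of $K_D^m\otimes L$ such that
\[
 |\sigma|(x)=1\quad\text{and}\quad
 \mathcal N(\sigma):=\int_D|\sigma|^{2/m}\,\omega^n<+\infty.
\]
This set is nonempty, since Cartan's Theorem~A gives a section over $D'$ which does not vanish at $x$. For $\sigma\in\mathcal A$, we have
\begin{equation}\label{eqn PL}
 \ddb\log|\sigma|^{2/m}\ge\Ric(\omega)-k\omega'
\end{equation}
as currents. Multiply the smooth metric of $K_D^{m-1}\otimes L$ by $|\sigma|^{-2(m-1)/m}$. By \eqref{eqn PL}, the curvature of the resulting singular metric is at least
\[
 -(m-1)\Ric(\omega)+mk\omega'+(m-1)\bigl(\Ric(\omega)-k\omega'\bigr)
 =k\omega'\ge C_U\,\omega.
\]
By Lemma~\ref{lem section} with $X=D$, there is a holomorphic section $\tau$ of $K_D^m\otimes L$ with
\[
 |\tau|(x)=1\quad\text{and}\quad
 \int_D|\tau|^2|\sigma|^{-2(m-1)/m}\,\omega^n\le C_U.
\]
By H\"older's inequality, $\tau\in\mathcal A$ and
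\[
 \mathcal N(\tau)\le C_U^{1/m}\,\mathcal N(\sigma)^{1-1/m}.
\]
It follows that $\inf_{\mathcal A}\mathcal N\le C_U$. Choose $\sigma\in\mathcal A$ with $\mathcal N(\sigma)\le2C_U$, and let $s:=\log|\sigma|^{2/m}$. By \eqref{eqn PL}, the proposition holds with $C_x:=2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm stochastic}]
In case (ii), we pass to the universal cover $\widetilde M$. The scalar curvature bound persists, since the covering map does not increase distances. A bounded positive solution of $\Delta u=u$ on $M$ lifts to $\widetilde M$. By \cite[Theorem~6.2]{Grigoryan}, it is therefore enough to treat $\widetilde M$. By the Hurewicz theorem, $H_2(\widetilde M,\mathbb Z)\cong\pi_2(M)$, so a positive multiple of the lifted form has periods in $2\pi\mathbb Z$. Thus, in both cases, we may assume that Proposition~\ref{prop weights} applies.

Given a nonempty open set, choose a closed coordinate ball $F$ inside it, with center $x$. For large $R$, let $s$ be given by Proposition~\ref{prop weights} with $D=B_{4R}$. Then
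\[
 \Delta s\ge-A_0(1+16R^2)-nC_x\ge-(16A_0+1)R^2
\]
once $R^2\ge A_0+nC_x$. Moreover, $s+C|z|^2$ is plurisubharmonic near $F$, for some $C$ independent of $R$. Since $s(x)=0$, the mean value inequality bounds the Euclidean average of $s$ over $F$ from below. Since $s_+\le e^s$, the integral of $s_+$ over $F$ is bounded above. Hence $\int_F|s|\,\omega^n$ is bounded independently of $R$. The hypotheses of Proposition~\ref{prop criterion} hold with $A:=16A_0+1$, and the theorem follows.
\end{proof}

\begin{remark}
By Chen's estimate \cite{Chen}, an instantaneously complete K\"ahler-Ricci flow satisfies $\Sc\ge-n/t$. Hence, on a Stein manifold, each of its positive-time slices is stochastically complete.
\end{remark}

\appendix
\section{The case of a long-time K\"ahler-Ricci flow}\label{sec appendix}

This appendix records the argument which suggested Theorem~\ref{thm main}. It is the proof of \cite[Lemma~3.2]{HP}, with $\mu$ in place of the reference volume form.

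\begin{proposition}
Let $\omega(t)$, $0\le t<+\infty$, be a smooth family of complete K\"ahler metrics with $\partial_t\omega=-\Ric(\omega)$ and $\Sc(\cdot,0)\ge-nK$, where $K\ge0$. If a smooth positive volume form $\mu$ satisfies \eqref{eqn negative}, then $\mu\le K^n\omega(0)^n$.
\end{proposition}

\begin{proof}
By Chen's estimate, see \cite[Corollary~2.4]{HP},
\begin{equation}\label{eqn chen}
 \Sc(\cdot,t)\ge-\frac{nK}{1+Kt}\ge-\frac nt.
\end{equation}
Consider
\[
 H:=\int_0^t\log\frac{\omega(\tau)^n}{\tau^n\mu}\,d\tau.
\]
The flow equation gives $\omega(t)=\omega(0)+t\theta+\ddb H$. By \eqref{eqn chen}, we have $\partial_t^2H=-\Sc-n/t\le0$, and hence $t\,\partial_tH\le H$. Taking the trace with respect to $\omega(t)$ and using \eqref{eqn negative}, we find
\[
 n-\Delta H\ge t\tr_{\omega(t)}\theta\ge ne^{-\partial_tH/n}.
\]
Wherever $H<0$, it follows that
\[
 (\partial_t-\Delta)H\ge\frac{(\partial_tH)^2}{2n}\ge\frac{H^2}{2nt^2}.
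\]
By \cite[Proposition~2.1]{HP}, a function which satisfies $(\partial_t-\Delta)H\ge\delta(t)H^2$ where it is negative, along a complete Ricci flow on $[\varepsilon,t]$, is at least $-(\int_\varepsilon^t\delta)^{-1}$ at time $t$. Letting $\varepsilon\to0^+$, we obtain $H\ge0$.

A nonnegative concave function on $[0,+\infty)$ is nondecreasing. Thus $\partial_tH\ge0$. Combining this with the integral of \eqref{eqn chen}, we obtain
\[
 t^n\mu\le\omega(t)^n\le(1+Kt)^n\,\omega(0)^n.
\]
Dividing by $t^n$ and letting $t\to+\infty$ completes the proof.
\end{proof}

\end{document}
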